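\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=black]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Hs}{\mathbb H}
\newcommand{\cL}{\mathcal L}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title[An Aronson--B\'enilan estimate for the one-phase Muskat problem]
{An Aronson--B\'enilan estimate and regularity up to the contact line for the one-phase Muskat problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
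We study the one-phase Muskat problem above a flat impermeable bed. The height may vanish, so the free surface meets the bed along a moving contact line. In every dimension, and for all bounded measurable heights, we prove an Aronson--B\'enilan estimate with the sharp constant. We deduce that compactly supported solutions become Lipschitz up to the contact line, with optimal decay of the slope. For planar flow we show that, after a time proportional to the initial height, the contact angle exists and its tangent is the speed of the contact point. A contact point that has started to move does not stop, and its path is $C^1$.
\end{abstract}

\maketitle

\section{Introduction}

We prove regularity results for the one-phase Muskat problem that hold up to the line where the free surface meets a rigid bed. The problem describes a fluid moving under gravity in a porous medium. For a height function $h(x,t)\ge0$, $x\in\R^d$, write
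\[
D(t)=\{(x,y): 0<y<h(x,t)\},\qquad \Gamma(t)=\{(x,y): y=h(x,t)>0\}
\]
for the fluid region and the free surface. By Darcy's law the velocity is $-\nabla\phi$, where $\phi=p+y$ and $p$ is the pressure. If $V$ is the normal velocity of $\Gamma(t)$ and $n$ is the outer normal, the problem is
\begin{equation}\label{eq:muskat}
\begin{cases}
\Delta p=0&\text{in }D(t),\\
p=0,\quad V=-\partial_n\phi&\text{on }\Gamma(t),\\
\partial_y\phi=0&\text{on }\{y=0,\ h>0\}.
\end{cases}
\end{equation}
We call $\{h(\cdot,t)>0\}$ the \emph{wet set}, its complement the \emph{dry set}, and its boundary the \emph{contact line}. The pressure on the bed is denoted by $P(x,t)=p(x,0,t)$. Every bounded measurable $h_0\ge0$ gives a unique global weak solution (Definition \ref{def:weak} and Proposition \ref{prop:wp}).

When the bed is at $y=-\infty$, \eqref{eq:muskat} is the equation $\partial_th=-G(h)h$, where $G$ is the Dirichlet-to-Neumann operator. Schwab, Tu and Turanova \cite{STT} proved that this equation is well posed in the viscosity sense in all dimensions, and that it preserves every modulus of continuity. Their proof uses the comparison property and the invariance of the equation under addition of constants. A bed destroys that invariance, and the equation degenerates where $h=0$.

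The wedges $h=c(ct-x_1)_+$, $p=(h-y)_+$, are exact solutions of \eqref{eq:muskat}. So one expects at best Lipschitz regularity across the contact line, and a line speed equal to the tangent of the contact angle. Results of this kind are classical for the porous medium equation
\begin{equation}\label{eq:pme}
\partial_th=h\Delta h+|\nabla h|^2,
\end{equation}
which Boussinesq introduced as the shallow approximation of \eqref{eq:muskat}. They rest on the Aronson--B\'enilan estimate $\Delta h\ge-\frac{d}{(d+2)t}$ of \cite{AB}. Our main result is that the full nonlocal problem satisfies such an estimate, with no assumption of shallowness.

\begin{theorem}\label{thm:AB}
Let $d\ge1$, let $0\le h_0\le K$ be measurable, and let $(h,p)$ solve \eqref{eq:muskat}.
\begin{enumerate}[(i)]
\item Almost everywhere in the fluid,
\[
-\partial_yp\ge\frac{y+t-K}{2t}.
\]
\item For each $\alpha>\frac d{d+2}$ there is $C=C(d,\alpha)$ such that, for $t>CK$,
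\begin{equation}\label{eq:AB}
\partial_y\phi\le\frac{\alpha y}{t}\qquad\text{a.e. in the fluid},
\end{equation}
and, in the sense of distributions on $\R^d\times(CK,\infty)$,
\begin{equation}\label{eq:LY}
\Delta P\ge-\frac\alpha t,\qquad
\partial_tP\ge|\nabla P|^2-\frac{\alpha P}t,\qquad
\partial_th\ge\frac12|\nabla h|^2-\frac{\alpha h}t.
\end{equation}
\end{enumerate}
\end{theorem}

Part (i) says that the Rayleigh--Taylor coefficient $-\partial_yp$ is uniformly positive after time $K$, up to the contact line. In part (ii), the constant $\frac d{d+2}$ cannot be lowered, and a delay proportional to $K$ is necessary; see Section \ref{sec:discussion}. From Theorem \ref{thm:AB} we obtain two regularity theorems.

\begin{theorem}\label{thm:Lip}
Let $d\ge1$, and let $h_0\ge0$ be bounded, nonzero, and compactly supported in the open ball $B_{R_0}$. There are $T_1$ and $C$, depending on $h_0$, such that the following hold for $t\ge T_1$.
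\begin{enumerate}[(i)]
\item The height $h$ is Lipschitz on $\R^d\times[T_1,\infty)$ and analytic in $x$ on the wet set, and
\[
h\le Ct^{-\frac d{d+2}},\qquad |\nabla h|\le Ct^{-\frac{d+1}{d+2}},\qquad |\partial_th|\le Ct^{-\frac{2d+2}{d+2}}.
\]
\item The wet set is $\{r\omega:\ \omega\in S^{d-1},\ 0\le r<\rho(\omega,t)\}$, where $\rho$ is Lipschitz and
\[
|\rho(\omega,t)-\rho(\omega',t)|\le2R_0|\omega-\omega'|,\qquad
0\le\partial_t\rho\le\frac{2\rho}t,\qquad
C^{-1}\le t^{-\frac1{d+2}}\rho\le C.
\]
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:2D}
Let $d=1$ and let $0\le h_0\le K$ be measurable. There is an absolute constant $C$ such that, for $t\ge CK$, $h$ is continuous and $|\partial_xh|\le C\sqrt{K/t}$.

Let $J=(t_0,t_1)$ with $t_0\ge CK$, and let $x_1$ be an interior point of the dry set for all $t\in J$. Suppose that the contact point $s(t)=\sup\{x<x_1:h(x,t)>0\}$ is finite on $J$. Then:
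\begin{enumerate}[(i)]
\item At every $t\in J$, $s$ has a right derivative $c(t)\ge0$, and
\[
h(s(t)-\xi,t)=c(t)\xi+o(\xi)\qquad\text{as }\xi\to0^+.
\]
That is, the contact angle exists, and its tangent is the speed of the contact point.
\item The function $s$ is locally Lipschitz and $t^5c(t)$ is nondecreasing.
\item There is $t_*\in[t_0,t_1]$ such that $s$ is constant on $(t_0,t_*)$, and $s$ is $C^1$ with $s'>0$ on $(t_*,t_1)$.
\end{enumerate}
\end{theorem}

\begin{rem}
Here is how these theorems relate to the closest earlier work.
\begin{itemize}
\item The large data theories in \cite{STT,DGN1,DGN2,AK} are set in infinite depth, where there is no contact line. The local theory in \cite{NP} allows a bed, but keeps the surface away from it. We know of no earlier regularity result at a moving contact line of \eqref{eq:muskat} for large data.
\item In infinite depth, the evolution equation of the Rayleigh--Taylor coefficient has a term of favorable sign; see Alazard \cite{Al} and also \cite{AMS}. That fact is the starting point of Proposition \ref{prop:mu}. Above a bed the sign is lost, and Proposition \ref{prop:mu} is the substitute.
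\item Theorem \ref{thm:Lip} is the counterpart of the theorem of Caffarelli, V\'azquez and Wolanski \cite{CVW} for \eqref{eq:pme}, and Theorem \ref{thm:2D} is the counterpart of results of Knerr \cite{Kn} and Caffarelli and Friedman \cite{CF}. We borrow the use of reflections and dilations from \cite{CVW}, and the convexity argument for the interface from \cite{CF}.
\item For $d\ge2$ we prove only that the contact line is Lipschitz. Higher regularity is left open.
\end{itemize}
\end{rem}

\subsection{Method of proof}
The usual proofs of the Aronson--B\'enilan estimate use a local equation for $\Delta h$, or the two-parameter scaling group of \eqref{eq:pme}. Problem \eqref{eq:muskat} has neither. We work instead with $\psi=\partial_y\phi$. This function is harmonic and vanishes on the bed, so a bound $\psi\le\kappa(t)y$ can first fail only on the free surface.

On the surface, the evolution of $\psi$ is governed by the normal derivative of
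\[
B=\partial_tp-|\nabla p|^2-\partial_yp .
\]
The function $B$ vanishes on $\Gamma$ and is superharmonic, but its flux through the bed has no sign. The main observation is that
\[
B+\tfrac{d+1}d(\psi-\psi_0)^2
\]
is still superharmonic for every constant $\psi_0$, and that its flux through the bed is a multiple of the flux of $B$. If $\psi_0$ is the value of $\psi$ at the point under consideration, the added square does not change the normal derivative there. This produces the quadratic damping that the estimate requires, with the sharp constant. The damping is strong enough only where $\psi<\frac12$, and two preliminary barriers bring every solution into that range.

\subsection{Outline of the paper}
Section \ref{sec:notation} fixes notation and the notion of solution. Section \ref{sec:operator} develops the properties of the linearized boundary operator. Theorems \ref{thm:AB}, \ref{thm:Lip} and \ref{thm:2D} are proved in Sections \ref{sec:AB}, \ref{sec:Lip} and \ref{sec:2D}. Section \ref{sec:discussion} discusses sharpness. The Appendix proves the existence, uniqueness and approximation results that we use.

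\subsection{Literature and earlier results}

\subsubsection{The one-phase Muskat problem}
Local well-posedness in subcritical Sobolev spaces is proved in \cite{AMS,NP}. In infinite depth, global solutions are constructed for periodic Lipschitz data in \cite{DGN1,DGN2}, and for uniformly continuous data in \cite{STT}. Alazard and Koch \cite{AK} use an obstacle problem to build a semi-flow, and prove global regularity for smooth data and eventual analyticity. Acute corners can persist for a positive time \cite{APW}. Regularity in the presence of a drift, away from fixed boundaries, is studied in \cite{Zh}.

\subsubsection{Flows that touch a rigid boundary}
Weak solutions of \eqref{eq:muskat} belong to the theory of the evolution dam problem \cite{To,Gi,Car}; see \cite{DM,Ig} for related uniqueness theorems. We do not regard their well-posedness as new. With surface tension, Darcy flows with contact points are studied in perturbative regimes in \cite{KM,BCG}. For two fluids in a half-plane, Zlato\v s \cite{Z} treats smooth interfaces that touch the bed tangentially, and shows that they can become singular in finite time.

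\subsubsection{The porous medium equation}
A general reference is \cite{Va}. Inequalities like \eqref{eq:LY} can be integrated along paths to give Harnack inequalities, an idea of Li and Yau \cite{LY} that was applied to \eqref{eq:pme} in \cite{AuB}. Higher regularity of the interface of \eqref{eq:pme} is proved in \cite{CW,KKV}.

\section{Notation}\label{sec:notation}

\begin{itemize}
\item Points of $\Hs=\R^d\times(0,\infty)$ are written $X=(x,y)$, and $e$ is the unit vector in the $y$ direction. For functions of $X$, the symbols $\nabla$ and $\Delta$ involve all $d+1$ variables.
\item We set $a=-\partial_yp$, $\psi=\partial_y\phi=1-a$, and $k=\frac{d+1}d$.
\item The maximum principle is applied in subsets of a horizontal strip, to functions of at most polynomial growth, with a Dirichlet or a Neumann inequality on the bed. After even reflection, this is the Phragm\'en--Lindel\"of principle in a strip.
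\end{itemize}

\begin{definition}\label{def:weak}
A \emph{weak solution} with datum $h_0$ is a pair $(\chi,p)$ of bounded functions on $\Hs\times(0,\infty)$, vanishing for $y\ge L$ for some $L$, such that
\[
0\le\chi\le1,\qquad p\ge0,\qquad p(1-\chi)=0,\qquad \nabla p\in L^2_\loc(\overline\Hs\times[0,\infty)),
\]
$\chi$ is weak-$*$ continuous in $t$ with $\chi(0)=\one_{\{y<h_0\}}$, and
\begin{equation}\label{eq:weak}
\int_\Hs\chi(t)\zeta(t)-\int_\Hs\chi(0)\zeta(0)=\int_0^t\!\!\int_\Hs\chi\,\partial_t\zeta-(\nabla p+\chi e)\cdot\nabla\zeta
\end{equation}
for all $t>0$ and all Lipschitz $\zeta$ with bounded support. The function $\zeta$ need not vanish on the bed.
\end{definition}

A datum is \emph{regular} if $h_0\in\delta+C_c^\infty(\R^d)$ and $\delta\le h_0\le K$ for some $\delta>0$. Any measurable $0\le h_0\le K$ is the $L^1_\loc$ limit of regular data $h_0^j$. To obtain them, truncate and mollify $h_0$, and replace the result $f_j$ by $\delta_j+(1-\delta_j/K)f_j$ with $\delta_j\to0$.

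\begin{proposition}\label{prop:wp}
\begin{enumerate}[(i)]
\item A regular datum gives a global classical solution with $\delta\le h\le K$ and $h-\delta\in C^1([0,\infty);H^N(\R^d))$ for every $N$. We call it a \emph{regular solution}.
\item A measurable datum $0\le h_0\le K$ gives a unique weak solution. It has the form $\chi=\one_{\{y<h\}}$, with $h_0-t\le h\le K$ and $\partial_yp\le0$.
\item If regular data $h_0^j$ converge to $h_0$ in $L^1_\loc$, then $h^j(t)\to h(t)$ in $L^1_\loc$ for every $t$, and $p^j\rightharpoonup p$ in $L^2_\loc([0,\infty);H^1_\loc(\overline\Hs))$.
\end{enumerate}
\end{proposition}

The proof is in the Appendix. By uniqueness, a weak solution can be restarted at any time.

\section{The linearized operator, $\cL$, and its properties}\label{sec:operator}

Unless stated otherwise, $h$ is a regular solution in this section. Then $\phi-\delta$ and its derivatives are bounded and tend to $0$ as $|x|\to\infty$, locally uniformly in $t$. The maximum principle and Hopf's lemma give $0<p\le K$ and $a>0$ in $D(t)$, and $a>0$ on $\Gamma(t)$.

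\subsection{The basic properties}
Set
\[
B=\partial_tp-|\nabla p|^2-\partial_yp,\qquad \cL=\partial_t-(2\nabla p+e)\cdot\nabla .
\]
The condition $V=-\partial_n\phi$ says that $B=0$ on $\Gamma$. On $\Gamma$ we have $\nabla_xp=a\nabla h$ and $\partial_tp=a\,\partial_th$, so it also reads
\begin{equation}\label{eq:ht}
\partial_th=a(1+|\nabla h|^2)-1.
\end{equation}
Since $p$ is harmonic and $\partial_yp=-1$ on the bed,
\begin{equation}\label{eq:B}
\Delta B=-2|D^2p|^2\ \text{ in }D(t),\qquad
\partial_yB=\partial_y\psi\ \text{ and }\ B=\partial_tP-|\nabla P|^2\ \text{ on }\{y=0\}.
\end{equation}
Both $B$ and $p$ vanish on the space-time surface $\Gamma$, where $\nabla p\ne0$. Hence there is a function $\mu$ on $\Gamma$ such that $\nabla_{X,t}B=\mu\nabla_{X,t}p$.

\begin{lemma}\label{lem:sym}
On $\Gamma$ we have $\cL y=2a-1$, and $\cL q=\mu q$ whenever $q$ is $a$, $\partial_{x_i}p$, or
\[
S=p-X\cdot\nabla p-(t-t_2)\partial_tp,\qquad t_2\in\R .
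\]
The function $S$ is harmonic, $\partial_yS=0$ on the bed, and $S=a\big(h-x\cdot\nabla h-(t-t_2)\partial_th\big)$ on $\Gamma$.
\end{lemma}

\begin{proof}
For any first derivative $\partial$ we have $\cL(\partial p)=\partial B$, which equals $\mu\,\partial p$ on $\Gamma$. Let $Y=X\cdot\nabla+(t-t_2)\partial_t$. Then $\partial S=-Y\partial p$, so on $\Gamma$ we get $\cL S=-YB=-\mu Yp=\mu S$. The other assertions are immediate.
\end{proof}

\begin{lemma}[First contact]\label{lem:contact}
Let $Z$ be smooth on the closed fluid region for $t$ in an interval, harmonic in $X$, and of at most polynomial growth. Assume that on the bed either $Z\ge0$ or $\partial_yZ\equiv0$. Assume also that $Z>0$ on $\Gamma(t)$ for $t$ near the left endpoint, and for large $|x|$, locally uniformly in $t$.

If $Z$ vanishes somewhere on $\Gamma$, let $t_0$ be the first such time and $X_0\in\Gamma(t_0)$ such a point. Then $Z\ge0$ in $D(t_0)$ and $\cL Z(X_0,t_0)<0$.
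\end{lemma}

\begin{proof}
The first claim is the maximum principle. Write $\cL=(\partial_t-\nabla\phi\cdot\nabla)-\nabla p\cdot\nabla$. The first term differentiates along a particle path, which stays in $\Gamma$, so its value on $Z$ at $(X_0,t_0)$ is nonpositive. The vector $\nabla p$ is an inner normal, so $\nabla p\cdot\nabla Z>0$ by Hopf's lemma.
\end{proof}

\subsection{Lower bounds for $\mu$}

\begin{proposition}\label{prop:mu}
Fix a time and a point $X_0\in\Gamma$, and let $\psi_0=\psi(X_0)$.
\begin{enumerate}[(i)]
\item If $\psi_0\ge\frac1{2k}$, then $\mu(X_0)\ge\frac1K\big(k\psi_0^2-\frac1{4k}\big)\ge0$.
\item If $\psi_0\le\frac1{2k}$ and $\partial_y\psi\le\kappa$ on the bed, then $\mu(X_0)\ge-(1-2k\psi_0)\kappa$.
\end{enumerate}
\end{proposition}

\begin{proof}
A symmetric trace-free matrix $A$ of size $d+1$ satisfies $|A|^2\ge k|Ae|^2$. Indeed, the other diagonal entries sum to $-A_{d+1,d+1}$, and the off-diagonal entries appear twice. Thus $|D^2p|^2\ge k|\nabla\psi|^2$. By \eqref{eq:B}, the function
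\[
\Theta=B+k(\psi-\psi_0)^2
\]
is superharmonic. It is nonnegative on $\Gamma$, and at $X_0$ it satisfies $\Theta=0$ and $\nabla\Theta=\mu\nabla p$. Therefore, for a constant $\lambda$,
\begin{equation}\label{eq:crit}
\Theta\ge\lambda p\ \text{ in }D\qquad\Longrightarrow\qquad\mu(X_0)\ge\lambda .
\end{equation}

For (ii), recall that $\psi=0$ on the bed. There $\partial_y\Theta=(1-2k\psi_0)\partial_y\psi$. With $\lambda=-(1-2k\psi_0)\kappa$, we get $\partial_y(\Theta-\lambda p)\le0$ on the bed. So $\Theta\ge\lambda p$ by the maximum principle, and \eqref{eq:crit} applies.

For (i), consider $E=B-\psi+k\psi^2$. It is superharmonic, $\partial_yE=0$ on the bed, and $E=k\psi^2-\psi\ge-\frac1{4k}$ on $\Gamma$. Hence $E\ge-\frac1{4k}$ everywhere. On the bed $E=B$, so there
\[
\Theta\ge k\psi_0^2-\tfrac1{4k}\ge\big(k\psi_0^2-\tfrac1{4k}\big)\frac pK .
\]
The inequality between the outer terms also holds on $\Gamma$, and hence in $D$. We conclude by \eqref{eq:crit}.
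\end{proof}

\subsection{Comparison results}

\begin{lemma}[Barriers]\label{lem:barrier}
Let $\bar h>0$ be smooth, and let $\bar\phi$ be smooth, harmonic and of polynomial growth on $\{0\le y\le\bar h\}$, with $\partial_y\bar\phi=0$ on the bed. Assume that $\bar\phi\ge y$ with equality exactly on $\{y=\bar h\}$, and that
\begin{equation}\label{eq:super}
\partial_t\bar\phi\ge|\nabla\bar\phi|^2-\partial_y\bar\phi\qquad\text{on }\{y=\bar h\le K\}.
\end{equation}
On a compact time interval, suppose that one of the following holds:
\begin{enumerate}[(a)]
\item $U=\R^d$, and $\bar h\to\infty$ as $|x|\to\infty$;
\item $d=1$, $U$ is a bounded interval, and $h<\bar h$, $\phi<\bar\phi$ over $\partial U$.
\end{enumerate}
If $h<\bar h$ on $\overline U$ initially, then this persists.
\end{lemma}

\begin{proof}
At a first contact, $\bar\phi-\phi$ is nonnegative in the fluid over $U$, and it is not identically zero. At the contact point $\nabla h=\nabla\bar h$, and Hopf's lemma gives $\bar a:=1-\partial_y\bar\phi>a$. By \eqref{eq:super} and \eqref{eq:ht},
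\[
\partial_t\bar h\ge\bar a(1+|\nabla h|^2)-1>\partial_th,
\]
which is impossible at a first contact.
\end{proof}

\begin{lemma}[Dry points]\label{lem:dry}
Let $h\le K$ be a weak solution. Suppose $h+db_0h^2\le b_0|x-x_0|^2$ at time $t_0$. Then
\[
h\le2b_0|x-x_0|^2\qquad\text{for }\ 0\le t-t_0\le\frac{c_d}{b_0(1+b_0K)} .
\]
In particular, if $h(t_0)$ has compact support, the radius of the support grows by at most $C_d(K+\sqrt{K\tau})$ in time $\tau$, and $\int h$ is conserved.
\end{lemma}

\begin{proof}
Take $\bar\phi=b(t)(|x-x_0|^2-dy^2+\ep)$. Where $\bar\phi=y$, we have $\partial_t\bar\phi=yb'/b$ and $b|x-x_0|^2\le y+dby^2$. Hence there
\[
|\nabla\bar\phi|^2-\partial_y\bar\phi\le(2d+4)by+4d(d+1)b^2y^2 .
\]
So \eqref{eq:super} holds if $b'=C_db^2(1+bK)$ and $b(t_0)=b_0$, and then $b\le2b_0$ on the stated interval. The regular approximations of $h(t_0)$ lie below this barrier for large $j$. Apply Lemma \ref{lem:barrier}(a), then let $j\to\infty$ and $\ep\to0$.

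If $h(t_0)=0$ in $B_r(x_0)$ and $r^2\ge2dK^2$, the hypothesis holds with $b_0=2K/r^2$. Applying this at a dense set of such points $x_0$ bounds the support. Conservation of $\int h$ then follows from \eqref{eq:weak}.
\end{proof}

\begin{lemma}[Reflection]\label{lem:reflect}
If $h_0=\delta$ outside $B_{R_0}$, then $h(x,t)\le h(x',t)$ whenever $|x|^2-|x'|^2\ge2R_0|x-x'|$. In particular $x\cdot\nabla h\le0$ for $|x|\ge R_0$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the open half-space of points closer to $x$ than to $x'$. It does not meet $B_{R_0}$. Let $h^*,p^*$ be the reflections of $h,p$ in $\partial\Sigma$, and let $m(t)=\sup_\Sigma(h-h^*)$. Then $m(0)=0$.

If $0<m<\delta$, the supremum is attained at some $x_0\in\Sigma$. Take $C\ge\sup|\partial_ya|$ and consider
\[
q=p(x,y+m)-(1+Cm)p^*(x,y)\qquad\text{on }\{x\in\Sigma,\ 0<y<h-m\}.
\]
This function is harmonic. It is nonpositive on the top and on the side, and $\partial_yq\ge0$ on the bed. So $q\le0$, with equality at the top point over $x_0$. Thus $a\le(1+Cm)a^*$ at the surface points over $x_0$, where also $\nabla h=\nabla h^*$. By \eqref{eq:ht}, $\partial_t(h-h^*)\le C'm$ at $x_0$. Gronwall's inequality gives $m\equiv0$.
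\end{proof}

\section{The Aronson--B\'enilan estimate, and the proof of Theorem \ref{thm:AB}}\label{sec:AB}

\begin{proof}[Proof of Theorem \ref{thm:AB}]
In Steps 1--4 the solution is regular, and no constant depends on $\delta$. Each barrier below is positive on $\Gamma$ for large $|x|$, because $\psi\to0$ and $h\to\delta$ there.

\medskip\noindent\textbf{Step 1.} The Rayleigh--Taylor bound.

Fix $K'>K$, and set $b=\frac{y+t-K'}{2t}$ and $Z=a-b$. In the fluid $b<\frac12$, and $b<0$ for small $t$. So Lemma \ref{lem:contact} applies. At a first contact $a=b<\frac12$. Hence $\psi_0>\frac12>\frac1{2k}$, and $\mu\ge0$ by Proposition \ref{prop:mu}(i). Also
\[
\cL b=\frac{1-2b}{2t}+\frac{2a-1}{2t}=0 .
\]
Thus $\cL Z=\mu a\ge0$, a contradiction. Letting $K'\to K$ proves (i). In particular $\psi\le\frac34$ for $t\ge2K$.

\medskip\noindent\textbf{Step 2.} Reaching the range $\psi<\frac12$.

Let $\psi_*$ be the midpoint of $\frac1{2k}$ and $\frac12$, and let $m_*=k\psi_*^2-\frac1{4k}>0$. For $t\ge2K$ set
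\[
F(t)=\max\Big\{\psi_*,\ \frac45-\frac{m_*(t-2K)}{5K}\Big\},\qquad Z=F-\psi .
\]
Apply Lemma \ref{lem:contact} on each of the two intervals where $F$ is affine. At a first contact $a\ge\frac15$ and $\mu\ge m_*/K$, so $\cL Z=F'+\mu a\ge0$. This is a contradiction. Hence $\psi\le\psi_*$ for $t\ge C_dK$.

\medskip\noindent\textbf{Step 3.} The linear barrier.

For $0<r<\frac12$ define
\[
g(r)=\frac{1-2r-(1-2kr)_+(1-r)}r=
\begin{cases}2k-1-2kr,&r\le\frac1{2k},\\[2pt] \frac1r-2,&r\ge\frac1{2k}.\end{cases}
\]
This function is positive and decreasing, and $g(0^+)=\frac{d+2}d$. We claim:
\begin{equation}\label{eq:claim}
\text{if $\psi\le r<\tfrac12$ for $t\ge T$, then }\ \psi\le\frac{y}{g(r)(t-T)}\ \text{ for }t>T .
\end{equation}
Let $\kappa(t)=\frac1{g(r)(t-T)}$, so that $\kappa'=-g(r)\kappa^2$, and let $Z=\kappa y-\psi$. Then $Z=0$ on the bed. Since $h\ge\delta$, we have $Z>0$ on $\Gamma(t)$ for $t$ near $T$.

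At a first contact, $\psi_0=\kappa y\in(0,r]$. Moreover $\psi\le\kappa y$ in the fluid, so $\partial_y\psi\le\kappa$ on the bed. Proposition \ref{prop:mu} gives $\mu\ge-(1-2k\psi_0)_+\kappa$. Hence
\begin{align*}
\cL Z=\kappa'y+\kappa(2a-1)+\mu a
&\ge\kappa\big[-g(r)\psi_0+1-2\psi_0-(1-2k\psi_0)_+(1-\psi_0)\big]\\
&=\kappa\psi_0\big[g(\psi_0)-g(r)\big]\ge0 .
\end{align*}
This contradicts Lemma \ref{lem:contact}, and proves \eqref{eq:claim}.

Now fix $\alpha>\frac d{d+2}$, and choose $r<\frac12$ with $1/g(r)<\alpha$. Apply \eqref{eq:claim} first with $\psi_*$ in place of $r$. Since $y\le K$, this gives $\psi\le r$ for $t\ge C(d,\alpha)K$. Apply \eqref{eq:claim} again from that time. After enlarging $C(d,\alpha)$, we obtain \eqref{eq:AB}, and also $\psi\le\frac14$.

\medskip\noindent\textbf{Step 4.} The inequalities \eqref{eq:LY}.

On the bed, \eqref{eq:AB} gives $\Delta P=-\partial_y\psi\ge-\alpha/t$. By \eqref{eq:B}, the function $B+\alpha p/t$ is superharmonic, vanishes on $\Gamma$, and has nonpositive $y$-derivative on the bed. So it is nonnegative, and on the bed this is the second inequality. The third follows from \eqref{eq:ht}, written as $\partial_th=a|\nabla h|^2-\psi$.

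\medskip\noindent\textbf{Step 5.} General data.

Part (i) and \eqref{eq:AB} can be written as
\[
-\partial_yp\ge\chi\,\frac{y+t-K}{2t},\qquad \partial_yp+\chi\le\chi\,\frac{\alpha y}t .
\]
They are linear in $(\chi,p)$, so they pass to the limit in Proposition \ref{prop:wp}(iii). The traces $P^j$ converge weakly to $P$. Testing \eqref{eq:LY} with nonnegative functions bounds $\nabla P^j$ and $\nabla h^j$ in $L^2_\loc$. Then \eqref{eq:LY} passes to the limit by weak lower semicontinuity.
\end{proof}

From now on we fix $\alpha=\frac{d+1}{d+2}<1$. We let $T_0=C_dK$ be a time from which \eqref{eq:AB}, \eqref{eq:LY} and $a\ge\frac34$ hold.

\begin{corollary}[Harnack inequality]\label{cor:harnack}
For regular solutions and $T_0\le t<t'$, put $I=\int_t^{t'}\tau^{-\alpha}d\tau$. Then
\begin{equation}\label{eq:harnack}
t'^\alpha h(x',t')\ge t^\alpha h(x,t)-\frac{|x-x'|^2}{2I},\qquad
t'^\alpha P(x',t')\ge t^\alpha P(x,t)-\frac{|x-x'|^2}{4I}.
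\end{equation}
For weak solutions, the first inequality holds for a.e.\ $x,x'$, and $t^\alpha h$ is nondecreasing in $t\ge T_0$. If $h_0$ has compact support and $M=\int h_0$, then
\begin{equation}\label{eq:sup}
h\le C_dM^{\frac2{d+2}}t^{-\frac d{d+2}}\qquad\text{for }t\ge T_0 .
\end{equation}
\end{corollary}

\begin{proof}
Along a path $x(\tau)$, \eqref{eq:LY} gives
\[
\frac d{d\tau}(\tau^\alpha h)\ge-\tfrac12\tau^\alpha|\dot x|^2,\qquad
\frac d{d\tau}(\tau^\alpha P)\ge-\tfrac14\tau^\alpha|\dot x|^2 .
\]
Choose $\dot x=(x'-x)\tau^{-\alpha}/I$ and integrate. The statements for weak solutions follow by approximation. With $t'=2t$ we get $h(x',2t)\ge\frac12h(x,t)-|x-x'|^2/(2t)$. Integrating the positive part in $x'$ gives $M\ge c_dt^{d/2}h(x,t)^{1+d/2}$.
\end{proof}

\section{Lipschitz regularity, and the proof of Theorem \ref{thm:Lip}}\label{sec:Lip}

By \eqref{eq:LY}, an upper bound for $\partial_th$ controls the slope. We get such a bound from the function $S$ of Lemma \ref{lem:sym}. The inequality \eqref{eq:LY} is also what makes $S$ positive at a suitable starting time.

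\begin{proof}[Proof of Theorem \ref{thm:Lip}]
Take regular approximations $h^j$ with $h_0^j=\delta_j$ outside $B_{R_0}$.

\medskip\noindent\textbf{Step 1.} A lower bound near the origin.

Mass is conserved, so $h(T_0)\not\equiv0$. Hence there are $c>0$ and a bounded sequence $x_j$ with $h^j(x_j,T_0)\ge c$ for large $j$. Since $\alpha<1$, the integral $\int_{T_0}^t\tau^{-\alpha}d\tau$ diverges as $t\to\infty$. So \eqref{eq:harnack} gives $h^j\ge c't^{-\alpha}$ in $B_{R_0}$ for all large $t$, uniformly in $j$. Using $\alpha<1$ again, we can fix $t_1\ge T_0$, independent of $j$, such that
\[
h^j(\cdot,t_1)>2R_0^2/t_1\qquad\text{in }B_{R_0}.
\]

\medskip\noindent\textbf{Step 2.} The dilation inequality.

We drop the index $j$ and take $t_2=\frac32t_1$ in the definition of $S$. On $\Gamma(t_1)$, by \eqref{eq:LY},
\[
\frac Sa=h-x\cdot\nabla h+\frac{t_1}2\partial_th\ge\frac h2-x\cdot\nabla h+\frac{t_1}4|\nabla h|^2 .
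\]
For $|x|\ge R_0$ the right side is positive by Lemma \ref{lem:reflect}. For $|x|<R_0$ it is at least $h/2-R_0^2/t_1>0$.

At later times, $S>0$ on $\Gamma$ for large $|x|$, since there $h\ge\delta$, $x\cdot\nabla h\le0$ and $\partial_th\to0$. At a first contact we would have $\cL S=\mu S=0$, which Lemma \ref{lem:contact} excludes. Therefore
\begin{equation}\label{eq:dil}
(t-t_2)\partial_th\le h-x\cdot\nabla h\qquad\text{for }t\ge t_1 .
\end{equation}
For $t\ge2t_2$, combining \eqref{eq:dil} with \eqref{eq:LY} gives
\[
\frac12|\nabla h|^2-\frac ht\le\partial_th\le\frac2t\big(h+|x||\nabla h|\big).
\]
Consequently
\begin{equation}\label{eq:grad}
|\nabla h|\le\frac{4|x|}t+\sqrt{\frac{6h}t},\qquad
|\partial_th|\le C\Big(\frac ht+\frac{|x|^2}{t^2}\Big).
\end{equation}
These bounds are uniform in $j$. So $h^j\to h$ locally uniformly for $t\ge2t_2$, and the weak solution satisfies \eqref{eq:grad}.

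\medskip\noindent\textbf{Step 3.} Decay and analyticity.

Restart the solution at a time $t\ge T_0$, and apply Lemma \ref{lem:dry} with $K$ replaced by the bound \eqref{eq:sup}. For large $t$, the radius of the support grows by at most $Ct^{1/(d+2)}$ during $[t,2t]$. Summing over dyadic intervals, the support lies in a ball of radius $Ct^{1/(d+2)}$. With \eqref{eq:sup} and \eqref{eq:grad}, this gives the bounds in (i).

For $t>K$, the function $w$ of Lemma \ref{lem:baiocchi} satisfies $\Delta w=\chi$ in $\Hs$ and vanishes for $y\ge h$. In the fluid, $\partial_yw$ is harmonic, nonpositive, and not identically zero on any component, so $w>0$ there. Thus $\Gamma(t)$ is a Lipschitz free boundary of the obstacle problem. It is analytic by the result recalled in Section \ref{ss:regular}.

\medskip\noindent\textbf{Step 4.} The contact line.

Suppose $r\ge2R_0$ and $0\le r'\le r-2R_0|\omega-\omega'|$. Then
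\[
2R_0|r\omega-r'\omega'|\le2R_0(r-r')+2R_0r'|\omega-\omega'|\le r^2-r'^2 .
\]
By Lemma \ref{lem:reflect}, if $r\omega$ is wet then so is $r'\omega'$. By \eqref{eq:sup} and conservation of mass, some wet point has $|x|\ge ct^{1/(d+2)}$. For large $t$, these two facts give the description of the wet set in (ii), the Lipschitz bound in $\omega$, and the lower bound on $\rho$.

The function $\rho$ is nondecreasing in $t$ because $t^\alpha h$ is. Finally, \eqref{eq:dil} shows that
\[
h\big(\lambda x,\,t_2+\lambda(t-t_2)\big)\le\lambda h(x,t)\qquad\text{for }\lambda\ge1,\ t\ge2t_2 .
\]
Hence $\rho/(t-t_2)$ is nonincreasing, and $\partial_t\rho\le2\rho/t$.
\end{proof}

\section{Planar flow, and the proof of Theorem \ref{thm:2D}}\label{sec:2D}

In this section $d=1$. The first inequality in \eqref{eq:LY} now says that $P$ is semiconvex.

\subsection{The slope bound and compactness}

\begin{lemma}\label{lem:slope}
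There is an absolute constant $C$ such that regular solutions satisfy $|\partial_xP|\le\sqrt{2K/t}$ and $|\partial_xh|\le\min\{\frac12,C\sqrt{K/t}\}$ for $t\ge T_2:=CK$.
\end{lemma}

\begin{proof}
The bound on $\partial_xP$ follows, for $t\ge T_0$, from $\partial_x^2P\ge-1/t$ and $0\le P\le K$.

The function $a-i\partial_xp$ is holomorphic and has positive real part, so $\vartheta=\arctan(\partial_xp/a)$ is harmonic. It equals $\arctan\partial_xP$ on the bed and $\arctan\partial_xh$ on $\Gamma$. By Lemma \ref{lem:sym}, $\cL\vartheta=0$ on $\Gamma$.

Fix $T\ge T_0$. For $t>T$, apply Lemma \ref{lem:contact} to
\[
Z=\sqrt{2K/T}+\frac{\pi y}{t-T}\mp\vartheta .
\]
At a first contact we have $y/(t-T)<\frac12$, since $|\vartheta|<\frac\pi2$. As $a\ge\frac34$,
\[
\cL Z=\frac\pi{t-T}\Big(2a-1-\frac y{t-T}\Big)>0,
\]
a contradiction. Hence $|\vartheta|\le\sqrt{2K/T}+\pi K/T$ at time $2T$, which proves the lemma.
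\end{proof}

Let $h\ge0$ be Lipschitz on $\R$. We call $p\in C(\overline\Hs)$ a \emph{pressure for $h$} if $p\ge0$, $p=0$ for $y\ge h$, and the even extension of $p+y$ is harmonic in $\{|y|<h\}$.

\begin{lemma}\label{lem:pressure}
\begin{enumerate}[(i)]
\item Let $h_j$ be uniformly Lipschitz and converge locally uniformly to $h$. If pressures $p_j$ for $h_j$ are locally uniformly bounded, a subsequence converges locally uniformly to a pressure for $h$. A bounded $h$ has at most one bounded pressure.
\item For any pressure, $P>0$ exactly on the wet set. If $P$ equals an affine function $l$ on a subinterval of a component of the wet set, then $h=l$ on that whole component.
\end{enumerate}
\end{lemma}

\begin{proof}
The sets $\{|y|<h_j\}$ satisfy a uniform exterior cone condition, and the boundary values of the extensions of $p_j+y$ are $|y|$. So the $p_j$ are locally uniformly H\"older continuous, which gives the convergence in (i). Uniqueness is the maximum principle.

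On the wet bed $\partial_yp=-1$ and $p\ge0$, so $P>0$. Finally, $p+y-l$ has zero Cauchy data on the subinterval, so it vanishes in the fluid over the component. On the free surface this says $h=l$.
\end{proof}

Testing \eqref{eq:weak} with functions of $x$ and $t$ gives
\begin{equation}\label{eq:Pi}
\partial_th=\partial_x^2\Pi,\qquad 0\le\Pi:=\int_0^hp\,dy\le Ph .
\end{equation}
Together with a Lipschitz bound in $x$, this gives equicontinuity in $t$. By Lemmas \ref{lem:slope} and \ref{lem:pressure}, the approximations $h^j,p^j$ of a weak solution therefore converge locally uniformly for $t\ge T_2$. So $h$ and $p$ are continuous there, and $p(t)$ is a pressure for $h(t)$. Lemma \ref{lem:slope}, both inequalities in \eqref{eq:harnack}, and $\partial_x^2P\ge-1/t$ hold at every such time. This proves the first assertion of Theorem \ref{thm:2D}.

We also note that interior dry points stay dry for a short time, uniformly on compact subsets of a dry interval. Indeed, if $h=0$ on $(x_0-r,x_0+r)$ and $|\partial_xh|\le\frac12$, then Lemma \ref{lem:dry} applies with $b_0=1/r$.

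\subsection{Travelling waves on a wet bed}
The wedges cannot serve as barriers for positive solutions. We replace them by explicit waves of a type familiar from the hodograph method. Let $c=\tan\theta>0$ and $\ell>0$. For $z=u+iv$ with $0\le v\le\theta$, set
\begin{equation}\label{eq:wave}
(x-ct)+iy=\ell(z-e^{-z}),\qquad \bar\phi=\ell\theta+c\ell\operatorname{Re}e^{-z}.
\end{equation}
The derivative of $z-e^{-z}$ has positive real part. So \eqref{eq:wave} maps the strip one-to-one onto a region $\{0\le y\le\bar h\}$, with $v=0$ going to the bed. The function $\bar\phi$ is harmonic and even in $y$, and
\[
\bar\phi-y=\ell(\theta-v)+\ell e^{-u}(c\cos v-\sin v)
\]
is nonnegative and vanishes exactly when $v=\theta$. Moreover
\[
\bar\phi+c(x-ct)=\ell\theta+c\ell u,
\]
and the conjugate function $c\ell v$ is constant on the free surface. So the velocity relative to the moving frame is tangent to the surface, and \eqref{eq:super} holds with equality.

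We have $\bar\phi,\bar h\ge\ell\theta$. As $\ell\to0$, both converge uniformly on bounded sets to $c(ct-x)_+$. Indeed, for $u\ge0$ both $\bar\phi$ and $(ct-x)_+$ are $O(\ell)$. For $u<0$ we have $\ell|u|=O(\ell\log\frac1\ell)$ on bounded sets, and we use the last display.

\subsection{The motion of a contact point}

\begin{proof}[Proof of Theorem \ref{thm:2D}(i)--(iii)]
The wet set increases with time and is open in space-time. So $s$ is nondecreasing and left continuous. By semiconvexity, the one-sided derivative $c(t)=-\partial_xP(s(t)^-,t)\ge0$ exists, and
\begin{equation}\label{eq:Plow}
P(s(t)-\xi,t)\ge c(t)\xi-\frac{\xi^2}{2t}\qquad\text{for }\xi\ge0 .
\end{equation}
We show that this $c(t)$ has the stated properties. From \eqref{eq:harnack} we will use
\begin{equation}\label{eq:HP}
P(x',t+\tau)\ge\frac{P(x,t)}{1+\tau/t}-\frac{|x-x'|^2}{4\tau}.
\end{equation}

\medskip\noindent\textbf{Step 1.} The contact angle.

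Fix $t$, and rescale $h$ and $p$ about $(s(t),0)$ as $r^{-1}h(s(t)+rx,t)$ and $r^{-1}p(s(t)+rx,ry,t)$. The rescaled pressures are locally bounded, because $0\le p\le P$ and $P$ is Lipschitz. By Lemma \ref{lem:pressure}(i), any sequence $r\to0$ has a subsequence along which they converge. The limit has bed pressure $c(t)(-x)_+$. By Lemma \ref{lem:pressure}(ii), its height is also $c(t)(-x)_+$. This proves the expansion of $h$ in (i).

\medskip\noindent\textbf{Step 2.} A lower bound for the speed.

Write $s=s(t)$, $c=c(t)$ and $\beta=\tau/t<\frac12$, and suppose $c>0$. Use \eqref{eq:HP} with $x=s-c\tau$, where $P\ge c^2\tau(1-\beta/2)$ by \eqref{eq:Plow}. Since $\frac{1-\beta/2}{1+\beta}\ge(1-\beta)^2$, all points with $|x'-x|<2c\tau(1-\beta)$ are wet at time $t+\tau$. Thus, if $t+\tau\in J$,
\begin{equation}\label{eq:slow}
s(t+\tau)\ge s(t)+c(t)\,\tau\,(1-2\tau/t).
\end{equation}
This is trivially true when $c=0$.

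\medskip\noindent\textbf{Step 3.} An upper bound for the speed.

Fix $c'>c$. By \eqref{eq:AB}, $\phi\le P+y^2/(2t)$ in the fluid. Using Step 1, choose $r>0$ with $s+r<x_1$ such that, at time $t$,
\[
h(s-\xi,t)\le c'\xi\ \text{ for }0\le\xi\le r,\qquad
\phi<c'r\ \text{ on the closed fluid column over }s-r .
\]
There is $\tau_0>0$ such that, during $[t,t+\tau_0]$, the second inequality persists and $[s+r,x_1]$ stays dry.

Fix $\eta>0$. Take the wave \eqref{eq:wave} of speed $c'$, translated so that its limit as $\ell\to0$ is $c'(s+\eta+c'\tau-x)_+$ at time $t+\tau$. For small $\ell$, and then for large $j$, the approximation $h^j$ satisfies the hypotheses of Lemma \ref{lem:barrier}(b) on $U=(s-r,s+r)$. Over $s+r$ we use that $h^j,p^j\to0$, while $\bar h,\bar\phi\ge\ell\theta$.

Let $j\to\infty$, then $\ell\to0$, then $\eta\to0$. We get $s(t+\tau)\le s+c'\tau$ for small $\tau$. With \eqref{eq:slow}, this shows that $s$ is continuous and has right derivative $c(t)$. This completes (i).

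\medskip\noindent\textbf{Step 4.} Convexity.

Let $\sigma=-t^{-4}$. For small $\tau/t$,
\[
\frac{\sigma(t+\tau)-\sigma(t)}{\sigma'(t)}=\tau\Big(1-\frac{5\tau}{2t}+O(\tau^2/t^2)\Big)\le\tau(1-2\tau/t).
\]
Regard $s$ as a function $f$ of $\sigma$. By \eqref{eq:slow}, on short intervals $f(\sigma_1)\ge f(\sigma)+f'_+(\sigma)(\sigma_1-\sigma)$ for $\sigma_1>\sigma$. Hence the chord slope
\[
\sigma\mapsto\frac{f(\sigma_1)-f(\sigma)}{\sigma_1-\sigma}
\]
is continuous with nonnegative right derivative, and so it is nondecreasing. Thus $f$ is convex, and $f'_+=t^5c(t)/4$ is nondecreasing and right continuous. This proves (ii). It also gives $t_*$ such that $c=0$ before $t_*$ and $c>0$ after $t_*$.

\medskip\noindent\textbf{Step 5.} Continuity of the speed.

Fix $\bar t\in(t_*,t_1)$ and let $c_-=c(\bar t^-)>0$. It remains to show that $c(\bar t)=c_-$. Consider
\[
h_r(x,\tau)=r^{-1}h\big(s(\bar t)+rx,\ \bar t+r\tau\big)
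\]
and the corresponding pressures. They are bounded by $C(|x|+|\tau|)$. By Lemma \ref{lem:slope} and \eqref{eq:Pi}, which is invariant under this scaling, the $h_r$ are locally equicontinuous. Along a sequence $r\to0$ they converge to a continuous $h^0$. For $\tau\le0$, the rescaled contact point converges to $c_-\tau$.

Fix $\tau<0$. Along a further subsequence, the rescaled pressures at time $\tau$ converge to a pressure for $h^0(\cdot,\tau)$. Call its trace on the bed $P^0$. By \eqref{eq:Plow},
\[
P^0(c_-\tau-\xi)\ge c_-\xi\qquad\text{for all }\xi>0 .
\]
In particular $(-\infty,c_-\tau)$ is wet. Next, apply \eqref{eq:HP} with $x'$ equal to the contact point at the rescaled time $\tau+\tau'<0$, where the pressure vanishes. In the limit,
\[
P^0(c_-\tau-\xi)\le\frac{(\xi+c_-\tau')^2}{4\tau'} .
\]
Choosing $\tau'=\xi/c_-$ gives $P^0(c_-\tau-\xi)=c_-\xi$ for $0<\xi<c_-|\tau|$. By Lemma \ref{lem:pressure}(ii),
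\[
h^0(x,\tau)=c_-(c_-\tau-x)\qquad\text{for all }x<c_-\tau .
\]
Letting $\tau\to0^-$ gives $h^0(x,0)=c_-|x|$ for $x<0$. By Step 1, $h^0(x,0)=c(\bar t)|x|$ there. So $c(\bar t)=c_-$, which proves (iii).
\end{proof}

\section{Further discussion of the results}\label{sec:discussion}

\subsection{The constant}
Suppose that a nonzero compactly supported solution satisfies \eqref{eq:AB} for large $t$, with some constant $\alpha>0$. Testing \eqref{eq:weak} with $y$ gives
\[
\frac d{dt}\int\frac{h^2}2=-\int_{D(t)}\partial_y\phi\ge-\frac\alpha t\int\frac{h^2}2 .
\]
So $\int h^2\ge ct^{-\alpha}$. On the other hand, \eqref{eq:sup} gives $\int h^2\le Ct^{-d/(d+2)}$. Hence $\alpha\ge\frac d{d+2}$.

The decay of the slope in Theorem \ref{thm:Lip} is also optimal, since the mass is constant and the support has radius of order $t^{1/(d+2)}$.

\subsection{The delay}
The last inequality in \eqref{eq:LY} cannot hold from a time $T<K$ for all data bounded by $K$. If it did, the proof of \eqref{eq:sup}, applied to mollifications of $h$, would bound $h$ at a fixed time $t\in(T,K)$ by a multiple of $M^{2/(d+2)}$. But a narrow column of height $K$ has arbitrarily small mass, and it still has height at least $K-t$ at time $t$.

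\subsection{Higher regularity}
For compactly supported data with $d=1$, Theorems \ref{thm:Lip} and \ref{thm:2D} show that the wet set is eventually an interval. Its endpoints move along $C^1$ paths, with positive and continuous contact angles. We do not know whether $s'$ can jump at $t_*$, as it can for \eqref{eq:pme} \cite{ACV}. For $d\ge2$, an analogue of the smoothness results in \cite{CW,KKV} would require a lower bound on the speed of the contact line, which we have not proved.

\appendix

\section{Background results about weak and regular solutions}

Here we prove Proposition \ref{prop:wp}. The transform below is the one of Baiocchi and Duvaut, taken along falling trajectories as in \cite{To,AK}. The continuation argument in Section \ref{ss:regular} adapts the use of the obstacle problem in \cite{AK}.

\subsection{Uniqueness}
Let $(\chi,p)$ be a weak solution. Suppose $\zeta\in L^2(0,\infty;H^1(\Hs))$ has bounded support, $\zeta\ge0$ and $\zeta(1-\chi)=0$. Then
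\begin{equation}\label{eq:orth}
\iint(\nabla p+\chi e)\cdot\nabla\zeta=0 .
\end{equation}
To see this, note that $\int(\chi(t\pm\tau)-\chi(t))\zeta(t)\le0$ for a.e.\ $t$. Express these differences by \eqref{eq:weak}, divide by $\tau$, integrate in $t$, and let $\tau\to0$. The two signs give the two inequalities.

Taking $\zeta=p\,\eta(x)^2$ on a bounded time interval shows that $\nabla p$ is bounded in $L^2$ on unit cylinders. The bound depends only on $d$, $L$ and $\sup p$.

Next take $\zeta=\min\{p/\ep,1\}\eta$, with $0\le\eta\in C_c^\infty(\Hs\times(0,\infty))$. Here $\iint\chi\,\partial_y\zeta=\iint\partial_y\zeta=0$. Dropping a nonnegative term and letting $\ep\to0$ gives $\Delta p\ge0$. Hence $(\partial_t-\partial_y)\chi\ge0$, that is,
\begin{equation}\label{eq:fall}
\chi(x,y,t)\ge\chi(x,y+t-s,s)\qquad\text{for }s<t .
\end{equation}

\begin{lemma}\label{lem:baiocchi}
Let
\[
w(x,y,t)=\int_0^tp(x,y+t-s,s)\,ds,\qquad Q(x,t)=\int_0^tw(x,0,s)\,ds .
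\]
Then $w(1-\chi)=0$, and for $\zeta\in C_c^\infty(\overline\Hs)$,
\begin{equation}\label{eq:baiocchi}
\int_\Hs\big(\chi(t)\zeta+\nabla w\cdot\nabla\zeta\big)+\int_{\R^d}\nabla Q\cdot\nabla_x\zeta(x,0)=\int_\Hs\chi(0)\,\zeta(x,(y-t)_+).
\end{equation}
In particular, $\Delta w=\chi(t)-\one_{\{y<h_0-t\}}$ in $\Hs$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:fall} and $p(1-\chi)=0$. For the second, use $\zeta(x,(y-t+s)_+)$ in \eqref{eq:weak}, where $s$ is the time variable. This test function is annihilated by $\partial_s-\partial_y$. The region $y>t-s$ produces the term with $w$. The region $y<t-s$ produces the term with $Q$, because $Q=\int_0^t\int_0^{t-s}p\,dy\,ds$.
\end{proof}

Now take two weak solutions with the same datum, both vanishing for $y\ge L$, and let $\chi,w,Q$ denote the differences. Then $\chi w\ge0$. Also $\partial_tQ=w(\cdot,0)$, and its $x$-gradient is in $L^2_\loc$, uniformly on unit cylinders.

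Let $\eta=e^{-\lambda\sqrt{1+|x|^2}}$ with $\lambda=\frac1{2L}$. After cutting off and mollifying in $x$, we may test the difference of the identities \eqref{eq:baiocchi} with $\eta w$. We obtain
\[
\int_\Hs\eta|\nabla w|^2+\frac12\frac d{dt}\int_{\R^d}\eta|\nabla Q|^2
\le\lambda\int_\Hs\eta|w||\nabla w|+\lambda\int_{\R^d}\eta|w(\cdot,0)||\nabla Q| .
\]
On each vertical line, $\int w^2\le L^2\int|\partial_yw|^2$ and $w(x,0)^2\le L\int|\partial_yw|^2$. So the right side is at most
\[
\frac34\int_\Hs\eta|\nabla w|^2+\lambda^2L\int_{\R^d}\eta|\nabla Q|^2 .
\]
Gronwall's inequality gives $w=0$. Hence the two functions $\chi$ agree, and so do the pressures $p=(\partial_t-\partial_y)w$.

\subsection{Regular solutions}\label{ss:regular}
We use two published results.
\begin{itemize}
\item (Nguyen and Pausader \cite{NP}.) Let $N>1+\frac d2$, $h_0-\delta\in H^N(\R^d)$ and $\inf h_0>0$. Then \eqref{eq:muskat} has a unique local solution with $h-\delta\in C([0,T];H^N)$. The time $T$ is bounded below in terms of $d$, $N$, $\delta$, $\|h_0-\delta\|_{H^N}$, and positive lower bounds for $h_0$ and for $a$ on $\Gamma(0)$.
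\item (Caffarelli \cite{Ca77,Ca98}; Kinderlehrer and Nirenberg \cite{KN}.) Let $w\ge0$ be a bounded solution of $\Delta w=\one_{\{w>0\}}$ in a ball of radius $r$ centered on the free boundary. Suppose $\{w>0\}$ is the subgraph of a Lipschitz function. Then this function is analytic in the concentric ball of radius $r/2$. Its derivatives of each order are bounded there in terms of $d$, $r$, $\sup w$ and the Lipschitz constant.
\end{itemize}

Fix a large $N$, and suppose that the solution with a regular datum exists on a maximal interval $[0,T)$ with $T<\infty$. At a global maximum or minimum of $h$, the function $\phi$ has a global extremum of the same kind, and $\partial_th=-\partial_y\phi$. Hence $\delta\le h\le K$.

If $F$ is smooth, convex and vanishes near $\delta$, then
\[
\frac d{dt}\int F(h)=-\int_{D(t)}F''(\phi)|\nabla\phi|^2\le0 .
\]
It follows that $\|h-\delta\|_{L^1}\le\|h_0-\delta\|_{L^1}$.

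Interior estimates for the even extension of $\phi$ give $|\nabla P|\le C_dK/\delta$. Take $\Lambda$ larger than this number and than $\|\nabla h_0\|_\infty$. Lemmas \ref{lem:sym} and \ref{lem:contact}, applied to $\Lambda a\pm\partial_{x_i}p$, give $|\partial_{x_i}h|\le\Lambda$ on $[0,T)$.

By \eqref{eq:ht}, $h+t$ is increasing in $t$, at a uniformly positive rate on $[0,T/2]$. So for $T/2\le t<T$, the surface $\Gamma(t)$ stays a fixed distance above both the bed and the graph of $h_0-t$. By Lemma \ref{lem:baiocchi}, $w$ solves the obstacle problem in balls of a fixed radius centered on $\Gamma(t)$, and $w\le KT$. The second cited result then bounds every derivative of $h$, uniformly for $T/2\le t<T$.

Integrating by parts, $\|D^Nh\|_{L^2}^2\le C\|h-\delta\|_{L^1}\|D^{2N}h\|_{L^\infty}$, so the $H^N$ norm stays bounded. Hopf's lemma, in these uniformly smooth domains, bounds $a$ below on $\Gamma(t)$. The solution therefore extends beyond $T$, a contradiction. Since $N$ is arbitrary, this proves Proposition \ref{prop:wp}(i).

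\subsection{Existence and approximation}
Let regular data $h_0^j$ converge to $h_0$ in $L^1_\loc$. The regular solutions, with $p^j$ extended by zero, are weak solutions. The $p^j$ are bounded by $K$ and, by \eqref{eq:orth}, bounded in $L^2_\loc H^1_\loc$. By \eqref{eq:weak}, the $\chi^j$ are then equicontinuous in time with values in $H^{-1}_\loc$.

Along a subsequence, $\chi^j\to\chi$ in $C([0,T];H^{-1}_\loc)$ for every $T$, and $p^j\rightharpoonup p$. These two convergences allow us to pass to the limit in $p^j(1-\chi^j)=0$. So $(\chi,p)$ is a weak solution, and by uniqueness the whole sequence converges. Both $\chi$ and $p$ are nonincreasing in $y$ and vanish for $y>K$.

By Lemma \ref{lem:baiocchi}, $\Delta w$ is bounded, so it vanishes a.e.\ on $\{w=0\}$. Thus $\chi=\one_{\{y<h_0-t\}}$ a.e.\ on $\{w=0\}$, while $\chi=1$ on $\{w>0\}$. Hence $\chi=\one_{\{y<h\}}$ with $h_0-t\le h\le K$. Finally, characteristic functions that converge weakly to a characteristic function converge in $L^1_\loc$. This proves Proposition \ref{prop:wp}(ii) and (iii).

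\end{document}
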